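\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,mathrsfs}

\makeatletter
\renewcommand\section{\@startsection{section}{1}{\z@}
  {-3.5ex\@plus-1ex\@minus-.2ex}{2.3ex\@plus.2ex}{\normalfont\large\scshape}}
\renewcommand\subsection{\@startsection{subsection}{2}{\z@}
  {3.25ex\@plus1ex\@minus.2ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\tp{top}
\DeclareMathOperator\soc{soc}
\DeclareMathOperator\ext{ext}
\DeclareMathOperator\Gr{Gr}
\newcommand\U{\mathbf U}
\newcommand\Ud{\dot{\mathbf U}}
\newcommand\Bd{\dot B}
\newcommand\out{\mathrm{out}}
\newcommand\iin{\mathrm{in}}
\newcommand\tr{{\mathsf t}}
\newcommand\rad{\mathfrak r}

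\begin{document}
\title{Semicanonical bases of modified enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We extend Lusztig's semicanonical basis from the positive part to the whole
modified enveloping algebra of a symmetric Kac-Moody algebra, with no
restriction on the weights. The new basis is compatible with the Weyl group,
and it induces bases in all extremal weight modules and in all tensor
products of a lowest weight and a highest weight integrable module. As an
application, every cluster monomial attached to an acyclic quiver, wild or
not, is the restriction of a generalized minor.
\end{abstract}

\section{Introduction}
\subsection{}
Let $\mathfrak g$ be the Kac-Moody algebra of a symmetric generalized Cartan
matrix $(a_{ij})_{i,j\in I}$, with Chevalley generators $e_i$, $h_i$, $f_i$
and weight lattice $\mathsf P$. The simple roots $\alpha_i$ are linearly
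independent. For $\zeta\in\mathsf P$ we write $\zeta_i=\langle h_i,\zeta\rangle$.
Let $\U$ be the enveloping algebra and let $\U^+$ and $\U^-$ be the
subalgebras generated by the $e_i$ and by the $f_i$. Lusztig's modified
algebra is
$$\Ud=\bigoplus_{\zeta\in\mathsf P}\U^-\U^+1_\zeta,$$
where the idempotent $1_\zeta$ projects onto the weight $\zeta$. We denote by
$u\mapsto u^\tr$ the antiautomorphism that exchanges $e_i$ and $f_i$ and
fixes each $1_\zeta$, and by $f_i^{(n)}$ the divided power $f_i^n/n!$.

The canonical basis of $\U^-$ extends to $\Ud$ \cite{Lusztig93}, and the
Weyl group plays a central part in the structure of this extension
\cite{Kashiwara94}. The semicanonical basis \cite{Lusztig00} has been
defined for $\U^\pm$. Baumann \cite{Baumann11} proved that it is compatible
with conjugation by $s_i=\exp(-e_i)\exp(f_i)\exp(-e_i)$, on the part of
$\U^+$ that this conjugation keeps inside $\U^+$. In this paper, we construct
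a semicanonical basis of the whole of $\Ud$, and we show that it is
compatible with left and with right multiplication by $s_i$ separately.

\subsection{}
\label{ss:Results}
The semicanonical basis $\{S(Z)\}$ of $\U^-$ is indexed by the irreducible
components $Z$ of the varieties of nilpotent modules over the preprojective
algebra. We write $|Z|\in\sum_i\mathbb N\alpha_i$ for the dimension-vector of
$Z$, and $\tp_iZ$ and $\soc_iZ$ for the multiplicities of the simple module
$S_i$ in the top and in the socle of a general module in $Z$.

Let $\Bd$ be the set of all triples $b=(Z_1,Z_2,\zeta)$ formed by two
components and a weight. For such a triple, we set
$\zeta'=\zeta-|Z_1|+|Z_2|$ and
$$b^\tr=(Z_2,Z_1,\zeta'),\qquad
\varepsilon_i(b)=\max(\tp_iZ_1,\ \soc_iZ_2-\zeta'_i),\qquad
\varepsilon_i^*(b)=\varepsilon_i(b^\tr).$$
In section~\ref{se:Pres}, we attach to $b$ a linear form $\rho_b$ on $\Ud$,
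supported on $1_{\zeta'}\Ud1_\zeta$. Roughly, one takes general modules
$X_1\in Z_1$ and $X_2\in Z_2$, and a general finitely presented module $L$
that maps onto $X_1\oplus X_2$. The weight $\zeta$ prescribes the difference
between the numbers of relations and of generators of $L$. The values of
$\rho_b$ are Euler characteristics of varieties of chains of submodules of
$L$. We prove the following statements.

\begin{description}
\item[(A)]
There is a unique basis $\{S(b)\mid b\in\Bd\}$ of $\Ud$ such that
$\rho_{b'}(S(b))=\delta_{b,b'}$. It is a basis of the $\mathbb Z$-form
generated by the divided powers. It contains all the elements $S(Z)1_\zeta$
and $S(Z)^\tr1_\zeta$, and $S(b)^\tr=S(b^\tr)$.
\item[(B)]
Let $\zeta\in\mathsf P$ and $I_0\subseteq I$. For $i\in I_0$, let $\lambda_i$
and $\mu_i$ be non-negative integers with $\mu_i-\lambda_i=\zeta_i$. Then
$$\sum_{i\in I_0}\Bigl(\Ud e_i^{\lambda_i+1}1_\zeta+
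\Ud f_i^{\mu_i+1}1_\zeta\Bigr)$$
is spanned by the $S(b)\in\Ud1_\zeta$ such that
$\varepsilon_i^*(b)>\lambda_i$ for some $i\in I_0$. For dominant weights
$\lambda$ and $\mu$, the nonzero vectors $S(b)(v_{-\lambda}\otimes v_\mu)$
form a basis of the tensor product of the simple modules of lowest weight
$-\lambda$ and of highest weight $\mu$.
\item[(C)]
For $i\in I$ and $n\geq0$, there is an explicit bijection $b\mapsto b^-$ from
$\{b\mid\varepsilon_i(b)=n\}$ onto
$\{b\mid\varepsilon_i(b)=0,\ \zeta'_i\geq n\}$ such that
\begin{equation}
\label{eq:Main}
\forall u\in\Ud,\qquad\rho_b(f_i^{(n)}u)=\rho_{b^-}(u).
\end{equation}
\item[(D)]
Suppose that $\varepsilon_i(b)=0$, and let $b^+$ be the preimage of $b$ under
the bijection in (C) for $n=\zeta'_i$. Then
$\rho_{b^+}(s_iu)=\rho_b(u)$ for all $u\in\Ud$.
\item[(E)]
Let $V(\zeta)$ be the integrable module freely generated by an extremal
vector $v_\zeta$ of weight $\zeta\in\mathsf P$. The nonzero vectors
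$S(b)v_\zeta$ form a basis of $V(\zeta)$.
\end{description}

Transposition gives the counterparts of (B)--(D) on the other side. In (E),
we follow Kashiwara \cite{Kashiwara94}: a weight vector $v$ in an integrable
module is extremal if, for every $i$, each vector $s_{i_k}\cdots s_{i_1}v$ is
killed by $e_i$ or by $f_i$.

\subsection{}
\label{ss:IntroMinors}
The form $\Delta_\zeta=\rho_{(0,0,\zeta)}$, dual to $1_\zeta$, is a diagonal
matrix coefficient of an extremal vector of weight $\zeta$. In other words,
it is a principal generalized minor on the Kac-Moody group.

An acyclic orientation $Q$ of the Dynkin diagram defines a Coxeter element,
hence a double Bruhat cell, which carries the cluster algebra of $Q$. In
finite type, Yang and Zelevinsky \cite{YangZelevinsky08} showed that all
cluster variables are restrictions of principal minors. Rupel, Stella and
Williams \cite{RSW1} conjectured that this persists for Kac-Moody groups, if
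one allows modules with neither a highest nor a lowest weight. In \cite{RSW2}
they proved it for the cluster monomials whose $\mathbf g$-vector lies in the
doubled Cambrian fan, which covers the affine types. We obtain the result for
every acyclic quiver.

\begin{description}
\item[(F)]
Each cluster monomial of $Q$, and more generally each generic cluster
character, is the restriction to the Coxeter double Bruhat cell of the minor
$\Delta_\zeta$, where $\zeta$ is its $\mathbf g$-vector.
\end{description}

The precise formula is (\ref{eq:Cluster}) below.

\subsection{}
The operators in section~\ref{se:Lattices} are modelled on Nakajima's action
on constructible functions \cite{Nakajima94}, in its formulation with
submodules of an injective module \cite{Lusztig00b,GLS06,SavageTingley11}.
That construction, like the convolution algebra of \cite{Nakajima98}, only
involves weights in the Tits cone. We reach the other weights by allowing
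submodules of infinite dimension. General presentations were studied by
Derksen and Fei \cite{DerksenFei15} and were used by Plamondon
\cite{Plamondon13} to describe generic bases of cluster algebras. The
geometric realizations in \cite{Hennecart22,Fei26} generalize Lusztig's in
other directions; they concern the positive part. Finally, the combinatorics
of $\Bd$ is that of Kashiwara's crystal of $\Ud$, and (A), (B) and (E) are the
analogs of results on the canonical basis in \cite{Lusztig93,Kashiwara94}.

We do not prove that our basis is stable under the automorphism that
exchanges $e_i$ and $f_i$. In (F), extremality is meant in Kashiwara's sense,
and we do not claim that the extremal vector spans its weight space.

\section{Lattices}
\label{se:Lattices}
In this section, we build integrable $\Ud$-modules from representations of
the preprojective algebra that may have infinite dimension.

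\subsection{}
\label{ss:Notation}
Let $(I,H,s,t)$ be the doubled Dynkin graph, with its involution
$h\mapsto h^*$, and choose signs $\epsilon(h)=-\epsilon(h^*)$. For a complex
representation $M$ of this graph and $i\in I$, we set
$\widetilde M_i=\bigoplus_{s(h)=i}M_{t(h)}$ and consider the maps
\begin{equation}
\label{eq:Complex}
M_i\xrightarrow{\ \out\ }\widetilde M_i\xrightarrow{\ \iin\ }M_i,
\end{equation}
with components $\epsilon(h)M_h$ and $M_{h^*}$. We call $M$ a module if
$\iin\circ\out=0$ for every $i$. A nilpotent module is a finite iterated
extension of the one-dimensional modules $S_i$.

Let $H_i^0(M)$, $H_i^1(M)$, $H_i^2(M)$ be the cohomology spaces of
(\ref{eq:Complex}), and let $\soc_iM$, $\ext_iM$, $\tp_iM$ be their
dimensions. Thus $H_i^0(M)=\Hom(S_i,M)$, $H_i^1(M)=\Ext^1(S_i,M)$ and
$H^2_i(M)^*=\Hom(M,S_i)$. A short exact sequence of modules gives a long exact
sequence of these spaces. For a nilpotent module $X$,
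\begin{equation}
\label{eq:Euler}
\soc_iX-\ext_iX+\tp_iX=\langle h_i,|X|\rangle.
\end{equation}

Integrals of constructible functions are taken with respect to the Euler
characteristic $\chi$. A nilpotent module $X$ defines a linear form $\delta_X$
on $\U^-$ \cite{Lusztig00}. Its value on $f_{i_1}\cdots f_{i_n}$ is the Euler
characteristic of the variety of composition series of $X$ with factors
$S_{i_1},\ldots,S_{i_n}$, read from the top.

\subsection{}
\label{ss:Setup}
We consider the following data:
\begin{description}
\item[(a)]
a module $J$ such that $H_i^1(J)=0$ for all $i$;
\item[(b)]
a submodule $L$ such that all the numbers $\tp_iL$ and $\soc_i(J/L)$ are
finite;
\item[(c)]
a weight $\eta$ such that $\eta_i=\soc_i(J/L)-\tp_iL$ for all $i$.
\end{description}
A lattice is a submodule $M\subseteq J$ such that $M/(M\cap L)$ and
$L/(M\cap L)$ are nilpotent. Its weight is
$\wt M=\eta-|M/(M\cap L)|+|L/(M\cap L)|$.

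Fix $i$. For a submodule $M$, let $M^-\subseteq M\subseteq M^+$ be the
submodules that agree with $M$ outside the vertex $i$ and satisfy
$M_i^-=\iin(\widetilde M_i)$ and $M_i^+=\out^{-1}(\widetilde M_i)$. Then
$\dim M/M^-=\tp_iM$ and $\dim M^+/M=\soc_i(J/M)$. We claim that for every
lattice $M$ these numbers are finite and
\begin{equation}
\label{eq:Index}
\soc_i(J/M)-\tp_iM=\langle h_i,\wt M\rangle.
\end{equation}

The claim holds for $L$, so it is enough to compare two lattices
$N\subset M$ with $M/N\cong S_j$. If $j=i$, then $M^\pm=N^\pm$, and both sides
of (\ref{eq:Index}) decrease by $2$ from $N$ to $M$. If $j\neq i$, then
$M_i=N_i$, and (a) implies that the sequence
$$0\to M_i^+/N_i^+\xrightarrow{\ \out\ }\widetilde M_i/\widetilde N_i
\xrightarrow{\ \iin\ }M_i^-/N_i^-\to0$$
is exact. Its middle term has dimension $-a_{ij}$, so both sides of
(\ref{eq:Index}) increase by $-a_{ij}$. This proves the claim.

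\subsection{}
\label{ss:Action}
The lattices that lie between two given lattices $A\subseteq B$ form a
projective variety $[A,B]$. Let $\mathscr M$ be the space of functions on the
set of lattices that are supported on some $[A,B]$ and are constructible
there. It is graded by $\wt$. For $\varphi\in\mathscr M$, we set
$$(f_i\varphi)(M)=\int_{M'\subset M,\ M/M'\cong S_i}\varphi(M'),\qquad
(e_i\varphi)(M)=\int_{M''\supset M,\ M''/M\cong S_i}\varphi(M'').$$
If $\varphi$ is supported on $[A,B]$, then all its images under powers of
$e_i$ or of $f_i$ are supported on $[A^-,B^+]$. Hence these operators preserve
$\mathscr M$ and are locally nilpotent. We now check that they make
$\mathscr M$ an integrable $\Ud$-module.

The numbers $(e_if_j\varphi)(M)$ and $(f_je_i\varphi)(M)$ are the integrals of
$\varphi(N)$ over the diagrams $M\subset M''\supset N$ and
$M\supset M'\subset N$, respectively. For $N\neq M$, we must have $M''=M+N$ and
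$M'=M\cap N$, and one diagram exists exactly when the other does. For $N=M$,
we must have $i=j$, and the diagrams form two projective spaces, with Euler
characteristics $\soc_i(J/M)$ and $\tp_iM$. Therefore
$[e_i,f_j]=\delta_{ij}h_i$, by (\ref{eq:Index}).

The Serre relations follow by a standard argument. For $i\neq j$, the operator
$z=(\ad f_i)^{1-a_{ij}}(f_j)$ commutes with $e_i$ and has negative
$h_i$-weight. Let $v$ be a vector of $h_i$-weight $-m$ killed by $f_i$. Then
$zv$ is killed by $e_i^{m+1}$ and has $h_i$-weight less than $-m$, so $zv=0$.
The vectors $e_i^kv$ span $\mathscr M$, hence $z=0$. The relations between the
$e_i$ are obtained in the same way.

\subsection{}
\label{ss:Coeff}
Let $\mathbf1_N\in\mathscr M$ be the indicator function of a lattice $N$. Two
lattices define a matrix coefficient
$$\Delta_{M,N}(u)=(u\mathbf1_N)(M),\qquad u\in\Ud.$$
The operators $e_i$ and $f_i$ are adjoint for the pairing
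$(\varphi,\psi)\mapsto\int\varphi\psi$, so
$\Delta_{M,N}(u^\tr)=\Delta_{N,M}(u)$. For homogeneous $x,y\in\U^-$ and
$\zeta=\wt N$, the definitions give
\begin{equation}
\label{eq:Coeff}
\Delta_{M,N}(xy^\tr1_\zeta)=\int_{K\subseteq M\cap N}
\delta_{M/K}(x)\;\delta_{N/K}(y),
\end{equation}
where $K$ runs over the submodules such that $(M\cap N)/K$ is nilpotent. In
particular, $\Delta_{M,N}$ only depends on $\zeta$ and on the two submodules
$M$ and $N$ of $M+N$. The definitions and (\ref{eq:Index}) also show that, for
$n=\tp_iM$ and $m=\langle h_i,\wt M\rangle$,
\begin{equation}
\label{eq:Strings}
\Delta_{M,N}(f_i^{(n)}u)=\Delta_{M^-,N}(u),\qquad
\Delta_{M,N}(f_i^{n+1}u)=\Delta_{M,N}(e_i^{n+m+1}u)=0.
\end{equation}

\subsection{}
\label{ss:Ambient}
Let $L$ be a module and $\eta$ a weight such that, for all $i$, the number
$\tp_iL$ is finite and
\begin{equation}
\label{eq:Room}
\ext_iL\leq\tp_iL+\eta_i.
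\end{equation}
We show that there is a module $J\supseteq L$ satisfying (a)--(c).

Set $n_i=\tp_iL+\eta_i$ and $L_0=L$. Choose $L_1\supseteq L_0$ with quotient
$\bigoplus_iS_i^{n_i}$, such that all the connecting maps
$\mathbb C^{n_i}\to H^1_i(L_0)$ are surjective. For $k\geq1$, the spaces
$H_i^1(L_k)$ are finite dimensional, and we choose $L_{k+1}\supseteq L_k$ with
quotient a direct sum of modules $S_i$, such that the connecting maps are
bijective. Let $J=\bigcup_kL_k$.

All the maps $H_i^1(L_k)\to H^1_i(L_{k+1})$ vanish, which gives (a). Now let
$k\geq1$ and let $v\in(L_{k+1})_i$ satisfy $\out(v)\in\widetilde L_i$. The
class of $\out(v)$ in $H_i^1(L_k)$ comes from $H_i^1(L_0)$, so it is zero. As
the connecting map is injective, $v$ lies in $L_k$. Therefore
$\soc_i(J/L)=\soc_i(L_1/L)=n_i$, which gives (b) and (c).

\subsection{}
This setting already yields the main identity of \cite{Baumann11}. If
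$\tp_iN=0$, then $e_i\mathbf1_N=0$, whence $s_i\mathbf1_N=\mathbf1_{N^+}$.
Moreover $s_i$ preserves the pairing of section~\ref{ss:Coeff}, because
$s_i^\tr=s_i^{-1}$. Thus
$$\Delta_{M^+,N^+}(s_ius_i^{-1})=\Delta_{M,N}(u)\qquad
\text{if}\quad\tp_iM=\tp_iN=0.$$
Take $N=0$ and take for $M=L$ a nilpotent module $X$ with $\tp_iX=0$. By (a),
the map $\out$ identifies $M_i^+/N_i^+$ with the kernel of
$\iin:\widetilde X_i\to X_i$. So $M^+/N^+$ is the image $\Sigma_iX$ of $X$
under the reflection functor of \cite{BaumannKamnitzer12}, and we get
$\delta_{\Sigma_iX}(s_ius_i^{-1})=\delta_X(u)$ whenever $u$ and
$s_ius_i^{-1}$ both lie in $\U^-$. This is Baumann's identity, written for
$\U^-$ and $\Sigma_i$.

\section{General presentations}
\label{se:Pres}
\subsection{}
\label{ss:Recall}
We recall the facts about nilpotent varieties that we need. A component $Z$
defines the form $\delta_Z$, equal to $\delta_X$ for general $X\in Z$.
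\begin{description}
\item[(d)]
The forms $\delta_Z$ are dual to a basis $\{S(Z)\}$ of $\U^-$, which is a
basis of the $\mathbb Z$-form. The subspace $f_i^n\U^-$ is spanned by the
$S(Z)$ with $\tp_iZ\geq n$, and $\U^-f_i^n$ is spanned by the $S(Z)$ with
$\soc_iZ\geq n$. (Sections~2 and~3 in \cite{Lusztig00}.)
\item[(e)]
Fix $i$ and $n$. There is a bijection $Z\mapsto Z^-$ from the components with
$\tp_i=n$ onto those with $\tp_i=0$. A nilpotent module $X$ with $\tp_iX=n$
belongs to $Z$ if and only if $X^-$ belongs to $Z^-$. The same holds for
$\soc_i$, with $X/H_i^0(X)$ in place of $X^-$. (Section~5.2 in
\cite{KashiwaraSaito97}.)
\end{description}
For $a\geq-\soc_iZ$, we denote by $Z^{[a]}$ the component with
$\soc_iZ^{[a]}=\soc_iZ+a$ that has the same image as $Z$ under the socle
version of (e).

\subsection{}
\label{ss:Data}
Let $\Pi$ be the preprojective algebra, completed with respect to the ideal
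$\rad$ generated by the arrows, and let $P_i$ be the projective cover of
$S_i$. Set $\widetilde P=\bigoplus_{s(h)=i}P_{t(h)}$. The generators of
$\widetilde P$ form an element $\gamma$ of the middle term of the complex
(\ref{eq:Complex}) for this module. We use the standard exact sequence
\begin{equation}
\label{eq:Koszul}
P_i\xrightarrow{\ \kappa\ }\widetilde P\xrightarrow{\ \theta\ }P_i\to S_i\to0.
\end{equation}
Here $\kappa(g)=\iin(\gamma)$ and $\theta(\gamma)=\out(g)$, where $g$ is the
generator of $P_i$. The same sequence for right modules says that
$H_i^1(P)=0$ for any finitely generated projective module $P$.

Let $b=(Z_1,Z_2,\zeta)$ and set $\eta=\zeta-|Z_1|$. Choose projective modules
$P^0=\bigoplus_iP_i^{p_i^0}$ and $P^1=\bigoplus_iP_i^{p_i^1}$ with
$$p^0_i\geq\tp_iZ_1+\tp_iZ_2,\qquad p_i^1-p_i^0=\eta_i.$$
A datum of type $b$ is a quadruple $D=(X_1,X_2,\pi,d)$, where $X_k\in Z_k$ and
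$$P^1\xrightarrow{\ d\ }P^0\xrightarrow{\ \pi=(\pi_1,\pi_2)\ }X_1\oplus X_2$$
are morphisms such that $\pi$ is surjective and $\pi d=0$. It defines modules
$$L=\coker d,\qquad M=\ker(L\to X_2),\qquad N=\ker(L\to X_1).$$
Thus $L=M+N$, $M/(M\cap N)\cong X_1$ and $N/(M\cap N)\cong X_2$.

The exact sequence
$$0\to H^1_i(L)\to H_i^2(dP^1)\to H^2_i(P^0)\to H^2_i(L)\to0$$
and the inequality $\tp_i(dP^1)\leq p_i^1$ imply (\ref{eq:Room}). By
section~\ref{ss:Ambient}, we can regard $M$ and $N$ as lattices, of weights
$\zeta'$ and $\zeta$. We write $\Delta_D$ for $\Delta_{M,N}$.

\subsection{}
\label{ss:General}
For large $n$, let $\mathscr D_n$ be the variety of data of type $b$ in which
$d$ is only given modulo $\rad^nP^0$. The triples $(X_1,X_2,\pi)$ form a
non-empty open subset in the product of $Z_1\times Z_2$ and a vector space,
and $\mathscr D_n$ is a vector bundle over this subset. Hence $\mathscr D_n$
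is irreducible, and the space $\mathscr D$ of all data is the limit of a tower
of surjective maps $\mathscr D_{n+1}\to\mathscr D_n$.

All the parameter spaces below are towers of this kind. Their open subsets
and constructible functions are those that come from a finite level. Their
irreducibility, and the density of a subset, are tested at each level.

Fix $u\in\Ud$. By (\ref{eq:Coeff}), the number $\Delta_D(u)$ only involves
nilpotent quotients of $L$ of bounded dimension, so it is a constructible
function of $D$. We define $\rho_b(u)$ to be its value on a dense open subset
of $\mathscr D$.

Let $\Gamma$ be the product of $\Aut P^0$, $\Aut P^1$ and the groups of base
change of $X_1$ and $X_2$. It acts on each $\mathscr D_n$ through a connected
algebraic group, and it preserves $\Delta_D$. Data in the same orbit are said
to be isomorphic. We will use the following principle.
\begin{description}
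\item[(f)]
Consider an algebraic family of data of type $b$ over an irreducible space
$\mathscr Y$. Suppose that the data isomorphic to its members are dense in
$\mathscr D$. Then every $\Gamma$-invariant constructible function has the
same general value on $\mathscr Y$ as on $\mathscr D$.
\end{description}
Indeed, after shrinking $\mathscr Y$ to choose bases in $X_1$ and $X_2$, we
get a dominant morphism $\Gamma\times\mathscr Y\to\mathscr D$.

Let us check that $\rho_b$ does not depend on $P^0$ and $P^1$. It suffices to
add a summand $P_j$ to both. For a general new datum, $\pi$ is already
surjective on $P^0$, so up to isomorphism $\pi$ vanishes on $P_j$. By (f), we
may restrict to the data with this property. Write
$d=\left(\begin{smallmatrix}d_{11}&d_{12}\\d_{21}&d_{22}\end{smallmatrix}\right)$,
with $d_{22}:P_j\to P_j$. On the open subset where $d_{22}$ is invertible,
replacing $d$ by $d_{11}-d_{12}d_{22}^{-1}d_{21}$ defines a surjective
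morphism onto the old space of data. It does not change $L$, $M$ and $N$, so
the general values agree.

\subsection{}
\label{ss:ProofA}
We prove (A). The elements $E(b)=S(Z_1)S(Z_2)^\tr1_\zeta$ form a basis of
$\Ud$ and of its $\mathbb Z$-form. Say that $c=(Y_1,Y_2,\zeta)$ is smaller than
$b=(Z_1,Z_2,\zeta)$ if $|Z_1|-|Y_1|$ and $|Z_2|-|Y_2|$ are equal to the same
nonzero sum of simple roots. Only finitely many triples are smaller than a
given one.

By (\ref{eq:Coeff}) and (d), the integer $\rho_c(E(b))$ equals $1$ if $c=b$,
and it vanishes unless $c=b$ or $c$ is smaller than $b$. Inverting this
unitriangular matrix, we obtain a unique family $S(b)$ dual to the $\rho_b$,
and
$$S(b)\in E(b)+\sum_{c\text{ smaller than }b}\mathbb Z\,E(c).$$
If $Z_1$ or $Z_2$ is zero, then no triple is smaller than $b$, so
$S(b)=E(b)$. Exchanging $X_1$ and $X_2$ turns a datum of type $b$ into a datum
of type $b^\tr$ and exchanges $M$ and $N$. Hence
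$\rho_{b^\tr}(u^\tr)=\rho_b(u)$, and $S(b)^\tr=S(b^\tr)$.

\subsection{}
\label{ss:Tops}
We claim that for a general datum of type $b$,
\begin{equation}
\label{eq:Tops}
\tp_iM=\varepsilon_i(b)\qquad\text{and}\qquad\tp_iN=\varepsilon_i^*(b).
\end{equation}
By symmetry, we need only consider $M$. Set $\Omega=\ker\pi$ and
$\Omega_2=\ker\pi_2$, so that $M=\Omega_2/dP^1$ and
$\Omega_2/\Omega\cong X_1$. The long exact sequence for $\Omega_2\subseteq P^0$
and (\ref{eq:Euler}) give
\begin{equation}
\label{eq:TopOmega}
\tp_i\Omega_2=p_i^0-\tp_iX_2+\ext_iX_2=p_i^1+\soc_iX_2-\zeta'_i.
\end{equation}
The space $H_i^2(M)$ is the cokernel of the composition
$$\mathbb C^{p_i^1}=H_i^2(P^1)\to H^2_i(\Omega)\to H_i^2(\Omega_2).$$
The second map has a cokernel of dimension $\tp_iX_1$, and the first map runs
over all linear maps as $d$ varies. So for general $d$, the cokernel has
dimension $\max(\tp_iX_1,\ \tp_i\Omega_2-p_i^1)$. This proves (\ref{eq:Tops}).

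Together with (\ref{eq:Strings}), we get, for $n=\varepsilon_i(b)$ and
$n^*=\varepsilon_i^*(b)$,
\begin{equation}
\label{eq:Vanish}
\rho_b(f_i^{n+1}u)=\rho_b(e_i^{n+\zeta'_i+1}u)=0,\qquad
\rho_b(ue_i^{n^*+1})=\rho_b(uf_i^{n^*+\zeta_i+1})=0.
\end{equation}

\subsection{}
We prove (B). Let $\mathfrak p$ be the left ideal in the statement. Call
$b=(Z_1,Z_2,\zeta)$ admissible if $\varepsilon_i^*(b)\leq\lambda_i$ for all
$i\in I_0$. This means that $\tp_iZ_2\leq\lambda_i$ and $\soc_iZ_1\leq\mu_i$
for these $i$. By (\ref{eq:Vanish}), the form $\rho_b$ vanishes on
$\mathfrak p$ when $b$ is admissible. So $\mathfrak p$ lies in the span of the
$S(b)$ with $b$ not admissible.

Conversely, suppose that $b$ is not admissible. By (d), one of the elements
$$S(Z_1)S(Z_2)^\tr1_\zeta\qquad\text{and}\qquad S(Z_2)^\tr S(Z_1)1_\zeta$$
lies in $\mathfrak p$. It is the sum of $S(b)$ and a combination of elements
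$S(c)$ with $c$ smaller than $b$. None of the $c$ that occur is admissible, by
the previous paragraph. By induction, $S(b)\in\mathfrak p$.

Now take $I_0=I$ and $\zeta=\mu-\lambda$. The ideal $\mathfrak p$ kills
$v_{-\lambda}\otimes v_\mu$. For admissible $b$, the vector
$S(b)(v_{-\lambda}\otimes v_\mu)$ equals
$S(Z_2)^\tr v_{-\lambda}\otimes S(Z_1)v_\mu$, up to terms of smaller degree in
both factors. By (d), these leading terms form a basis of the tensor product.
This completes the proof of (B).

\section{Proof of (\ref{eq:Main})}
\label{se:Main}
Throughout this section, $i$ is fixed. In view of (\ref{eq:Strings}), the point
is to show that the pair $(M^-,N)$ is general when $(M,N)$ is general.

\subsection{}
\label{ss:Bijection}
Let $b=(Z_1,Z_2,\zeta)$. We set
$$n=\varepsilon_i(b),\qquad t=\tp_iZ_1,\qquad a=n-t,\qquad
b^-=(Z_1^-,Z_2^{[a]},\zeta).$$
Passing from $b$ to $b^-$ replaces $\zeta'$ by $\zeta'+n\alpha_i$. Put
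$\xi=\zeta'_i+2n$ and $\sigma=\soc_iZ_2+a$. The definition of
$\varepsilon_i(b)$ can be rewritten as
\begin{equation}
\label{eq:Inverse}
t=\min(n,\ \xi-\sigma).
\end{equation}
Thus $\sigma\leq\xi$, so $\varepsilon_i(b^-)=0$. Also
$\xi\geq\sigma+t\geq n$.

Conversely, suppose given $n$ and a triple $b^-$ with $\varepsilon_i(b^-)=0$
and $\xi\geq n$. Then (\ref{eq:Inverse}) defines $t\geq0$ such that $a=n-t$
lies between $0$ and $\sigma$, and (e) gives back a unique $b$. So
$b\mapsto b^-$ is a bijection as stated in (C).

\subsection{}
We first reduce (\ref{eq:Main}) to the case $a=0$. Suppose that $a>0$ and set
$b^\flat=(Z_1,Z_2^{[a]},\zeta)$. Then $\varepsilon_i(b^\flat)=t$ and
$(b^\flat)^-=b^-$, so the reduction amounts to the equality
\begin{equation}
\label{eq:Flat}
\rho_b(f_i^{(n)}u)=\rho_{b^\flat}(f_i^{(t)}u).
\end{equation}
The weight $\eta$ is the same for $b$ and for $b^\flat$, and we use the same
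large modules $P^0$ and $P^1$ for both.

Let $\mathscr Y$ be the space of pairs $(D,\psi)$, where $D$ is a datum of
type $b$ with $\soc_iX_2=\soc_iZ_2$, and $\psi:\Omega_2\to S_i^a$ is a
morphism such that $\psi d=0$ and $\psi|_\Omega$ is surjective. By
(\ref{eq:TopOmega}), the spaces $\Hom(\Omega_2,S_i^a)$ form a vector bundle.
Choosing successively $(X_1,X_2,\pi)$, then $\psi$, and then
$d:P^1\to\Omega\cap\ker\psi$, we see that $\mathscr Y$ is irreducible if it is
not empty.

For a general datum $D$, the space $\Hom(M,S_i)$ has dimension $t+a$, by
(\ref{eq:Tops}). The morphisms that vanish on the image of $\Omega$ form the
subspace $\Hom(X_1,S_i)$, of dimension $t$. A basis of a complement provides a
suitable $\psi$. Hence $\mathscr Y$ is not empty, and (f) applies to the
family of the data $D$.

A point $(D,\psi)$ also defines $X_2^\flat=P^0/\ker\psi$, an extension of
$X_2$ by $S_i^a$. We have $\soc_iX_2^\flat=\soc_iX_2+a$, and the two modules
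have the same quotient by $H_i^0$. Thus $X_2^\flat\in Z_2^{[a]}$, by (e). As
$\psi|_\Omega$ is surjective, $P^0$ maps onto $X_1\oplus X_2^\flat$. We obtain
a datum $D^\flat$ of type $b^\flat$, with the same $d$. Every datum of type
$b^\flat$ with $\soc_iX_2^\flat=\soc_iZ_2^{[a]}$ arises in this way up to
isomorphism: divide $X_2^\flat$ by any submodule isomorphic to $S_i^a$ and use
(e) again. So (f) applies to the family of the data $D^\flat$ as well.

The data $D$ and $D^\flat$ have the same $L$ and the same $N$. Their lattices
$M$ and $M^\flat$ only differ at the vertex $i$, so $M^-=(M^\flat)^-$. At a
general point of $\mathscr Y$, both sides of (\ref{eq:Flat}) are therefore
equal to $\Delta_{M^-,N}(u)$, by (\ref{eq:Strings}) and (\ref{eq:Tops}).

\subsection{}
\label{ss:StepA}
From now on $a=0$, that is, $\soc_iZ_2-\zeta'_i\leq t$. We only consider
modules in $Z_1$, $Z_1^-$ and $Z_2$ at which $\tp_i$ takes its general value.
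For $Z_2$, we also require that $\ext_i$ takes its general value, say $e$.

We choose $P^0=P_i^t\oplus F$, where $P_i$ occurs $\tp_iZ_2$ times in $F$ and
each other $P_j$ occurs a large number of times. By (\ref{eq:Euler}),
\begin{equation}
\label{eq:Enough}
p_i^1=t+\tp_iZ_2+\zeta'_i-\langle h_i,|Z_2|\rangle
=(t+\zeta'_i-\soc_iZ_2)+e\geq e.
\end{equation}
In particular, $p_i^1\geq0$, so this choice is allowed. Set
$$R=(\rad P_i)^t\oplus F,\qquad\bar P^0=\widetilde P^t\oplus F,\qquad
\bar P^1=P_i^t\oplus P^1.$$
The sequence (\ref{eq:Koszul}) gives an exact sequence
$P_i^t\to\bar P^0\to R\to0$, whose maps we again call $\kappa$ and $\theta$.
The modules $\bar P^0$ and $\bar P^1$ satisfy the conditions of
section~\ref{ss:Data} for the type $b^-$.

Let $\mathscr Y$ be the space of data $D$ of type $b$ with
$\pi_1(F)\subseteq X_1^-$, endowed with a morphism $\bar d:P^1\to\bar P^0$
such that $d=\theta\bar d$. The condition on $\pi_1$ implies that
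$R=\pi^{-1}(X_1^-\oplus X_2)$. Hence $\pi\theta$ maps onto $X_1^-\oplus X_2$,
and $\bar d$ can be any morphism into its kernel. So $\mathscr Y$ is
irreducible. The condition on $\pi_1$ can always be met after an automorphism
of $P^0$, and then $d$ has a lift $\bar d$, because $\ker\pi\subseteq R$.
Therefore (f) applies to $\mathscr Y$.

A point of $\mathscr Y$ defines a datum
$$\bar D=\bigl(X_1^-,\ X_2,\ \pi\theta,\ (\kappa,\bar d)\bigr)$$
of type $b^-$, with cokernel $R/dP^1$. Its two lattices are $N$ and the
preimage of $X_1^-$ in $M$. At a general point we have $\tp_iM=t$, so this
preimage is $M^-$, and
$$\Delta_D(f_i^{(t)}u)=\Delta_{\bar D}(u).$$
By (f), it remains to show that the data isomorphic to some $\bar D$ are dense
among the data of type $b^-$.

\subsection{}
Let $(\bar X_1,X_2,\bar\pi,(k,\bar d))$ be a datum of type $b^-$, where $k$ is
defined on $P_i^t$ and $\bar d$ on $P^1$. The surjection $\bar\pi$ induces an
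isomorphism on $H_i^2$, since both spaces have dimension $\tp_iZ_2$. So each
$r\in(\ker\bar\pi)_i$ has the form $\iin(v)$, with $v$ in the middle term of
(\ref{eq:Complex}) for $\bar P^0$. The element $\bar\pi_2(v)$ is a cocycle, and
its class
$$c(r)\in H^1_i(X_2)$$
does not depend on $v$, because $H_i^1(\bar P^0)=0$. The linear map $c$ is
surjective: given a cocycle $w$ for $X_2$, lift $(0,w)$ through $\bar\pi$ to
an element $v$ and take $r=\iin(v)$.

Let $\mathscr Z$ be the space of data such that $c$ vanishes on the images
under $k$ of the $t$ generators of $P_i^t$. It is irreducible, since $c$ has
constant rank $e$. The module $\bar P^1$ has $t+p_i^1$ generators at the vertex
$i$. By (\ref{eq:Enough}), after a linear change of these generators, $c$
vanishes on the images of the first $t$ of them. Hence $\Gamma\mathscr Z$ is
dense, and so is $\Gamma\mathscr Z'$ for any non-empty open subset
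$\mathscr Z'$ of $\mathscr Z$.

Writing the images of the generators under $k$ in the form $\iin(v)$ gives a
morphism $g:\widetilde P^t\to\bar P^0$ such that $k=g\kappa$. The reduction of
$g$ modulo $\rad$ is determined by $k$ modulo $\rad^2$, because the
preprojective relations are quadratic. Let $\mathscr Z'$ be the open subset of
$\mathscr Z$ where this reduction is injective. The data $\bar D$ lie in
$\mathscr Z'$: for them $g$ is the inclusion, and the relevant classes $c(r)$
vanish because $\theta(\gamma)$ is a coboundary. So $\mathscr Z'$ is not empty.

Take a datum in $\mathscr Z'$. Its map $g$ is a split injection, so after an
automorphism of $\bar P^0$ we have $k=\kappa$. Then $\bar\pi$ factors through a
surjection $R\to\bar X_1\oplus X_2$. The vanishing of the classes $c(r)$ says
exactly that the second component extends to a morphism $\pi_2:P^0\to X_2$.
Let $\pi_1:P^0\to X_1$ be the pushout of the first component along
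$R\subseteq P^0$. Then $X_1/\bar X_1\cong S_i^t$. As $\tp_i\bar X_1=0$, we have
$X_1^-=\bar X_1$, and so $X_1\in Z_1$, by (e). The map $\pi=(\pi_1,\pi_2)$ is
surjective, since its image contains $\bar X_1\oplus X_2$ and maps onto
$X_1/\bar X_1$. Thus $(X_1,X_2,\pi,\theta\bar d)$ and $\bar d$ form a point of
$\mathscr Y$, whose datum $\bar D$ is the given one.

This establishes the required density, and completes the proof of
(\ref{eq:Main}) and of (C).

\section{Extremal vectors and minors}
\subsection{}
\label{ss:ProofD}
Let $\mathscr O$ be the space of linear forms on $\Ud$ that are supported on
finitely many subspaces $1_{\zeta'}\Ud1_\zeta$ and that vanish on all left and
right multiples of sufficiently large powers of the $e_i$ and the $f_i$. The
formulas
$$(x\triangleright\rho)(u)=\rho(x^\tr u),\qquad(x\cdot\rho)(u)=\rho(ux)$$
define two commuting integrable actions of $\U$ on $\mathscr O$. This gives a
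meaning to $\rho(s_iu)$ and $\rho(us_i)$. By (\ref{eq:Vanish}), each $\rho_b$
belongs to $\mathscr O$.

We prove (D). Set $m=\zeta'_i$. For the first action, $\rho_{b^+}$ has
$h_i$-weight $-m$ and is killed by $f_i$, by (\ref{eq:Vanish}). On such a
vector, $s_i^{-1}$ acts as $e_i^{(m)}$. Since $s_i^\tr=s_i^{-1}$, we get from
(\ref{eq:Main})
$$\rho_{b^+}(s_iu)=(s_i^{-1}\triangleright\rho_{b^+})(u)
=\rho_{b^+}(f_i^{(m)}u)=\rho_b(u).$$

\subsection{}
\label{ss:ProofE}
We prove (E). For $b=(Z_1,Z_2,\zeta)$, we always have
$\varepsilon_i^*(b)\geq\max(0,-\zeta_i)$. We call $b$ $i$-extremal in the case
of equality. Then $\rho_b$ is killed by $e_i$ or by $f_i$ for the second
action. The transpose of (C) provides an involution $r_i$ of the set of
$i$-extremal triples, which changes $\zeta$ to $s_i\zeta$. It is given by
$r_ib=((b^\tr)^+)^\tr$ when $\zeta_i\geq0$. The transpose of (D) gives
\begin{equation}
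\label{eq:Right}
s_i\cdot\rho_b=\pm\rho_{r_ib}.
\end{equation}
We call $b$ extremal if every sequence of involutions $r_i$ can be applied
to it.

Let $v$ be an extremal vector of weight $\zeta$ in an integrable module. By
(B) for $I_0=\{i\}$, we have $S(b)v=0$ unless $b$ is $i$-extremal. We claim
that in the latter case
\begin{equation}
\label{eq:Transport}
S(b)v=\pm S(r_ib)\,s_iv.
\end{equation}
We may assume that $m=\zeta_i\geq0$, so that $v=e_i^{(m)}s_iv$. By the
transpose of (\ref{eq:Main}), the element $S(b)e_i^{(m)}$ is the sum of
$S(r_ib)$ and a combination of elements $S(c)$ with $\varepsilon_i^*(c)>m$.
These last elements kill $s_iv$, whence (\ref{eq:Transport}).

Iterating (\ref{eq:Transport}), we find that $S(b)v_\zeta=0$ unless $b$ is
extremal. If $b$ is extremal, then $\rho_b$ is an extremal vector for the
second action, by (\ref{eq:Right}). So there is a morphism
$V(\zeta)\to\mathscr O$ that sends $v_\zeta$ to $\rho_b$. Composing it with the
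evaluation at $1_{\zeta'}$, we get a linear form on $V(\zeta)$ with value
$\delta_{b,c}$ on $S(c)v_\zeta$. The vectors $S(b)v_\zeta$ with $b$ extremal
are therefore linearly independent, and (E) follows.

\subsection{}
The triple $b_\zeta=(0,0,\zeta)$ is $i$-extremal for every $i$. Suppose that
$m=\zeta_i\geq0$. Formula (\ref{eq:Inverse}) gives
$b_\zeta^+=(S_i^m,0,\zeta)$, and then $r_i(b_\zeta^+)=b_{s_i\zeta}$. By (D) and
(\ref{eq:Right}),
$$s_i\cdot\Delta_\zeta=\pm\,s_i\triangleright\Delta_{s_i\zeta}.$$
This relation also holds for $\zeta_i<0$, because $s_i^2$ acts on weight
vectors by signs. Since the two actions commute, it follows that
$\Delta_\zeta$ is an extremal vector for the second action.

Let $\phi$ be the linear form on $\mathscr O$ given by evaluation at
$1_\zeta$. It vanishes on the weight spaces of weight other than $\zeta$, and
$\phi(\Delta_\zeta)=1$. The function $g\mapsto\phi(g\cdot\Delta_\zeta)$ on the
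Kac-Moody group is thus a principal generalized minor. We denote it again by
$\Delta_\zeta$.

\subsection{}
Finally, we prove (F). Number $I=\{1,\ldots,r\}$ so that each arrow $i\to j$
of $Q$ has $i<j$. The elements
$$g=\exp(a_1f_1)\cdots\exp(a_rf_r)\;h\;\exp(c_re_r)\cdots\exp(c_1e_1),$$
with $a_i,c_i\in\mathbb C^*$ and $h$ in the maximal torus, fill a dense subset
of the Coxeter double Bruhat cell. Let $\omega_i$ be the fundamental weights,
and set
$$x_i=h^{\omega_i},\qquad\hat y_i=a_ic_i\,h^{\alpha_i},\qquad
y_i=\hat y_i\prod_{i\to j}x_j\prod_{j\to i}x_j^{-1}.$$
The functions $x_i$ and $y_i$ are algebraically independent. They form the
initial seed, with principal coefficients, of the cluster algebra of $Q$ on
this cell; compare \cite{YangZelevinsky08,RSW1}.

Take $\zeta=\sum_i\zeta_i\omega_i$. For $\nu=\sum_i\nu^i\alpha_i$ with
$\nu^i\geq0$, set $f^\nu=f_1^{(\nu^1)}\cdots f_r^{(\nu^r)}$ and
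$\hat y^\nu=\prod_i\hat y_i^{\nu^i}$. Expanding the exponentials, we get
$$\Delta_\zeta(g)=h^\zeta\sum_\nu
\Delta_\zeta\bigl(f^\nu(f^\nu)^\tr1_\zeta\bigr)\;\hat y^\nu.$$
For a datum of type $b_\zeta$, we have $M=N=L=\coker d$, where $d$ is an
arbitrary morphism $P^1\to P^0$. For a nilpotent module $Y$ of
dimension-vector $\nu$, the number $\delta_Y(f^\nu)$ is $1$ if all the arrows
outside $Q$ act by zero on $Y$, and it is $0$ otherwise. So by
(\ref{eq:Coeff}), the coefficient of $\hat y^\nu$ is the Euler characteristic
of the variety $\Gr^\nu(L_Q)$ of quotients of dimension-vector $\nu$ of
$L_Q=\mathbb CQ\otimes_\Pi L$. Therefore
\begin{equation}
\label{eq:Cluster}
\Delta_\zeta(g)=x_1^{\zeta_1}\cdots x_r^{\zeta_r}\;
\sum_\nu\chi\bigl(\Gr^\nu(L_Q)\bigr)\;\hat y^\nu.
\end{equation}

The map $d\mapsto\mathbb CQ\otimes_\Pi d$ is linear and surjective. Hence in
(\ref{eq:Cluster}), the module $L_Q$ is the cokernel of a general morphism
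between projective $\mathbb CQ$-modules whose multiplicities differ by
$(\zeta_i)$. The right hand side is then, by definition, the generic cluster
character with $\mathbf g$-vector $(\zeta_i)$. By the Caldero-Chapoton formula
\cite{CalderoKeller06,DWZ10}, every cluster monomial is the character of a
rigid object, and so equals the generic character with the same
$\mathbf g$-vector; see \cite{Plamondon13}. This proves (F).

\end{document}
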